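\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[round]{natbib}
\usepackage{tikz}
\newtheorem{exmp}{Example}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\eps{\varepsilon}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}

\title{Three-Term Progressions in Convex Sets:\\ A Kloosterman Fraction Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a convex set of $n$ real numbers contains $O_\eps(n^{5/3-1/843+\eps})$ three-term arithmetic progressions. Thus the bound $O(n^{5/3})$ of Garaev and Schoen is not sharp. The same estimate holds for the equation $a+b=s$ when $a$ and $b$ range over convex sets and $s$ over an arbitrary set, all of size $n$, whereas the exponent $5/3$ is attained if only one of the sets is convex. No smoothness or spacing is assumed. The proof compares three consecutive representations of a sum and reduces the problem to a trilinear form with Kloosterman fractions. As an application we bound the number of integer points near the level curves of a sum of two convex functions.
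\end{abstract}

\section{Introduction}\label{intro}

This paper is about the number of equally spaced triples in a sequence whose gaps keep growing. Such a sequence is the image of an arithmetic progression under a strictly convex function, and one expects the function to destroy most of the additive structure of the progression. How much can survive is not known, even for progressions of length three.

A set $A=\{a_1<\dots<a_n\}\subset\mathbb{R}$ is \emph{convex} if the gaps $a_{i+1}-a_i$ are strictly increasing. Let
\[
T_3(A)=\#\{(a,b,c)\in A^3: a+b=2c\},\qquad r_{A+B}(x)=\#\{(a,b)\in A\times B: a+b=x\}.
\]
The known bounds for convex sets of size $n$ are
\begin{equation}\label{eq:known}
n^{3/2}\ll \max_A T_3(A)\ll n^{5/3}.
\end{equation}
The upper bound is implicit in \cite{garaev00} and also follows from \cite{schoen14}. The lower bound is due to \cite{bfr26}, who conjecture that it is correct up to a factor $n^{o(1)}$. To our knowledge it has remained open even whether $T_3(A)=o(n^{5/3})$.

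We show that $5/3$ is not the true exponent. For every $\eps>0$ and every convex set of size $n$,
\begin{equation}\label{eq:main}
T_3(A)\ll_\eps n^{5/3-1/843+\eps}.
\end{equation}
There are two standard routes to the upper bound in \eqref{eq:known}. The following examples explain why neither of them can be pushed further on its own.

\begin{exmp}\label{ex:one}\emph{\textbf{(One sum at a time)}}
For convex $A$, \cite{schoen14} proved that $r_{A+A}(x)\ll n^{2/3}$ for every $x$. Summing over $x=2c$, $c\in A$, gives the exponent $5/3$. The pointwise bound is a form of the theorem of \cite{jarnik26} that a strictly convex curve has $O(n^{2/3})$ integer points in $[1,n]^2$, and \cite{bfr26} show that it is attained. An improvement must therefore show that many sums cannot be extremal simultaneously.
\end{exmp}

\begin{exmp}\label{ex:two}\emph{\textbf{(One convex set at a time)}}
Let $A$ be convex and $B,S$ arbitrary, all of size $O(n)$. The Szemer\'edi--Trotter theorem gives $\sum_{s\in S}r_{A+B}(s)\ll n^{5/3}$ (see \citealp{enr00}; \citealp{ikrt06}). This is also sharp. Take a strictly convex increasing $f:[1,n]\to[1,n]$ whose graph has $\gg n^{2/3}$ integer points, as constructed by Jarn\'ik, and put $A=\{f(1),\dots,f(n)\}$, $B=\{1,\dots,n\}$ and $S=\{1,\dots,2n\}$. An improvement must therefore use the convexity of at least two of the three sets.
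\end{exmp}

Our argument uses the convexity of exactly two of them. We prove that, for convex $A$ and $B$, only $O_\eps(n^{140/141+\eps})$ sums can have $\gg n^{2/3}$ representations, where the Szemer\'edi--Trotter theorem allows $O(n)$. This yields the bound \eqref{eq:main} for every linear equation in three variables with nonzero coefficients. Nothing is assumed about the gaps beyond their order.

The saving is small, and we do not prove the conjectured exponent $3/2$. Remark \ref{rem:limit} describes the limit of the method.

The closest earlier arguments are the elementary proofs of \cite{garaev00} and \cite{bhr22}, which count pairs of nearby representations of a sum. Our proof starts in the same way but counts triples. Determinants of consecutive integer points on a curve go back to Jarn\'ik, and \cite{sd74} used them to improve the exponent $2/3$ for dilates of a fixed curve with three derivatives. We have no smoothness, and we average over the sums instead. The analytic input is the estimate of \cite{bc18} for Kloosterman fractions with arbitrary coefficients, which refines \cite{dfi97a}. The use of such estimates to solve determinant equations is due to \cite{dfi97b}. What we add is the reduction: once the distance between two consecutive representations is fixed, the two unknown convex sets enter only through the arbitrary coefficients.

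Related work concerns the conjecture of Erd\H{o}s that $|A\pm A|\ge n^{2-o(1)}$ for convex $A$. \cite{enr00} proved the exponent $3/2$, and \cite{cdw26} recently reached $5/3$ for differences and $8/5$ for sums. If $E(A)$ is the number of solutions of $a+b=c+d$ in $A$, then $T_3(A)\le (nE(A))^{1/2}$. To improve \eqref{eq:known} in this way one would need an exponent below $7/3$ for $E(A)$, well beyond the exponent $123/50$ of \cite{bloom25}. Such an energy bound would also improve both results of \cite{cdw26}.

Section \ref{idea} sketches the argument informally. Section \ref{formal} states the results and proves the main proposition, and Section \ref{appl} gives the application to integer points. The remaining proofs and all lemmas are collected in the Appendix.

\section{Main idea}\label{idea}

Let $A=\{a_i\}$ and $B=\{b_j\}$ be convex sets of size $n$, and plot the representations $a_i+b_j=x$ of a fixed $x$ as integer points $(i,j)$. They are the vertices of a convex polygonal line. Figure \ref{fig} shows three consecutive ones. In the first step $i$ rises by $u$, $j$ falls by $v$, and both summands move by the same distance $\ell$. The second step has parameters $u',v',\ell'$.

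\begin{figure}[ht]
\caption{Three consecutive representations of $x=a+b$, plotted by their indices}\label{fig}
\begin{center}
\begin{tikzpicture}[scale=1]
\foreach \p in {0,...,6} \foreach \q in {0,...,3} \fill[gray!50] (\p,\q) circle (1pt);
\draw[->,thick,blue] (0,3)--(4,2) node[midway,below left] {$(u,-v)$};
\draw[->,thick,blue] (4,2)--(6,0) node[midway,below left] {$(u',-v')$};
\fill (0,3) circle (2pt) node[above] {$(a-\ell,\,b+\ell)$};
\fill (4,2) circle (2pt) node[above right] {$(a,b)$};
\fill (6,0) circle (2pt) node[right] {$(a+\ell',\,b-\ell')$};
\end{tikzpicture}
\end{center}
\end{figure}

Suppose that $x$ has about $n^{2/3}$ representations. Then $u,v,u',v'$ are typically of size $K=n^{1/3}$, and $N=uv'-u'v$ is typically a bounded positive integer. By strict convexity $(\ell,u)$ determines $a$ and $(\ell,v)$ determines $b$. There are $O(nK)$ possible pairs $(\ell,u)$ and $O(K)$ values of $v$, so all such $x$ together have $O(nK^2)=O(n^{5/3})$ typical steps. This is the classical bound. It can be attained only if, for typical $\ell$, a positive proportion of all pairs $(u,v)$ occur as a step that is followed by another one.

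Now fix $\ell$ and $N$, and compute the ratio $\sigma=\ell'/\ell$ of the two spacings in two ways. If $A$ and $B$ were equally spaced we would have $u'=u\sigma$ and $v'=v\sigma$. Convexity makes the first quantity smaller and the second larger:
\[
u'=u(\sigma-\phi_u(\sigma)),\qquad v'=v(\sigma+\psi_v(\sigma)).
\]
Here $\phi_u$ and $\psi_v$ are increasing functions that measure the curvature of $A$ near $a$ and of $B$ near $b$. We know little else about them, but the first depends only on $u$ and the second only on $v$. The determinant condition gives both
\[
\phi_u(\sigma)+\psi_v(\sigma)=\frac{N}{uv}
\qquad\text{and}\qquad
\sigma\approx\frac{u'}{u}\equiv-\frac{N\bar v}{u}\pmod 1,
\]
where $\bar v$ is the inverse of $v$ modulo $u$, assuming that they are coprime. The first relation locates $\sigma$ by comparisons in which $u$ and $v$ can be separated cheaply. The fraction in the second relation is equidistributed on every large product set of pairs $(u,v)$. Hence the two values of $\sigma$ rarely agree.

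\section{Formal definitions and results}\label{formal}

We write $e(t)=e^{2\pi i t}$ and $\|t\|$ for the distance from $t$ to the nearest integer. Implied constants depend at most on $\eps$, an arbitrarily small positive number whose value may change from line to line.

\subsection{Extending a step}

We first treat a fixed distance $\ell$, in a form that does not mention the sets $A$ and $B$.

\begin{assumption}\label{A1}
\begin{enumerate}[(a)]
\item $K\ge2$ is real, $N$ is an integer with $1\le N\le K$, and $\cU,\cV$ are sets of integers in $[1,K]$.
\item For each $u\in\cU$ and $v\in\cV$ the functions $\phi_u,\psi_v:[0,1]\to[0,\infty)$ are convex and vanish at $0$.
\end{enumerate}
\end{assumption}

Call $(u,v)\in\cU\times\cV$ \emph{$N$-extendable} if there are $\sigma\in(0,1]$ and integers $u',v'$ such that
\begin{equation}\label{eq:ext}
u'=u(\sigma-\phi_u(\sigma)),\qquad v'=v(\sigma+\psi_v(\sigma)),\qquad uv'-u'v=N.
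\end{equation}
Trivially there are at most $K(|\cU||\cV|)^{1/2}$ such pairs. The next proposition saves a power of $K$.

\begin{proposition}\label{prop}
Under Assumption \ref{A1}, the number of $N$-extendable pairs is
\[
\ll K^{1-1/47+\eps}(|\cU||\cV|)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put
\[
W=(|\cU||\cV|)^{1/2},\qquad M=\lfloor K^{1/47}\rfloor,\qquad \theta=1/M.
\]
We have to prove the bound $O(\theta K^{1+\eps}W)$. By the trivial bound we may assume that $M\ge16$. The pairs with $u\le\theta^2K$ number at most $(\theta^2K|\cU|)^{1/2}(K|\cV|)^{1/2}=\theta KW$, and the same holds for $v$. We discard them and assume from now on that $u,v>\theta^2K$.

\medskip
\textbf{Step 1.} We locate $\sigma$ using convexity. Let $\Phi_{uv}=\phi_u+\psi_v$. This function is nonnegative and convex and vanishes at $0$, so both $\Phi_{uv}(z)$ and $\Phi_{uv}(z)/z$ are nondecreasing. For an extendable pair, \eqref{eq:ext} gives
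\begin{equation}\label{eq:Phi}
\Phi_{uv}(\sigma)=\frac{N}{uv}.
\end{equation}

Cover $(\theta^2K,K]$ by $R\ll\theta^{-1/2}\log K$ disjoint intervals $[U,(1+\sqrt\theta)U)$ with $\theta^2K\le U\le K$. A \emph{box} is a product of two of these intervals. On the box with lower left corner $(U,V)$ define
\[
L(u,v)=\frac{N}{UV}\Big(\frac Uu+\frac Vv-1\Big).
\]
Both $1-U/u$ and $1-V/v$ lie in $[0,\sqrt\theta]$, and $\sqrt\theta\le1/4$. Hence $L(u,v)\ge N/(2UV)$. Moreover,
\[
\frac N{uv}-L(u,v)=\frac N{UV}\Big(1-\frac Uu\Big)\Big(1-\frac Vv\Big),
\]
so that
\begin{equation}\label{eq:L}
0<L(u,v)\le\frac N{uv}\le(1+2\theta)L(u,v).
\end{equation}
For every pair, extendable or not, let $\mu(u,v)$ be the largest $m\in\{0,1,\dots,M\}$ such that $\Phi_{uv}(m\theta)\le L(u,v)$.

Let $(u,v)$ be extendable. By \eqref{eq:Phi}, \eqref{eq:L} and the monotonicity of $\Phi_{uv}(z)/z$, we have $\Phi_{uv}(z)>L(u,v)$ for $z>\sigma$ and $\Phi_{uv}(z)\le L(u,v)$ for $z\le\sigma/(1+2\theta)$. It follows that $\sigma-3\theta\le\theta\mu(u,v)\le\sigma$. Also, since $M^5\le K$,
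\[
0\le\sigma-\frac{u'}u=\phi_u(\sigma)\le\frac N{uv}\le\frac{1}{\theta^4K}\le\theta.
\]
Therefore
\begin{equation}\label{eq:close}
\Big|\frac{u'}u-\theta\mu(u,v)\Big|\le3\theta.
\end{equation}

\textbf{Step 2.} We turn \eqref{eq:close} into an exponential sum. If $(u,v)$ is extendable then $g=\gcd(u,v)$ divides $N$. As $N$ has $O(K^\eps)$ divisors, it suffices to bound the number $P_g$ of extendable pairs with a given $g$. The interval $[1,K]$ contains at most $K/g$ multiples of $g$, so
\begin{equation}\label{eq:g}
\#\{(u,v)\in\cU\times\cV:\gcd(u,v)=g\}\le KW/g.
\end{equation}
This is enough if $g>M/6$. Assume that $g\le M/6$ and put $H=\lfloor M/(6g)\rfloor$. Then $H\ge1$ and
\begin{equation}\label{eq:H}
6g\theta\le 1/H\le12g\theta.
\end{equation}

Write $u=gu_1$, $v=gv_1$ and $N=gN_1$, and let $\bar v_1$ be the inverse of $v_1$ modulo $u_1$. From $u_1v'-u'v_1=N_1$ we get $u'\equiv-N_1\bar v_1\pmod{u_1}$. Multiplying \eqref{eq:close} by $g$ yields
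\[
\Big\|\frac{N_1\bar v_1}{u_1}+g\theta\mu(u,v)\Big\|\le3g\theta\le\frac1{2H}.
\]
We majorise the indicator of this condition by Lemma \ref{lem:fejer} and sum over all pairs with $\gcd(u,v)=g$. By \eqref{eq:g} and \eqref{eq:H} the constant term contributes $O(\theta KW)$. Thus
\begin{equation}\label{eq:Pg}
P_g\ll\theta KW+\sum_{Q}\sum_{m=0}^M|\Sigma(Q,m)|,
\end{equation}
where $Q$ runs over the boxes, $c_h=H^{-1}(1-h/H)$, and
\[
\Sigma(Q,m)=\sum_{1\le h<H}c_h\,e(hg\theta m)\sum_{\substack{(u,v)\in Q\cap(\cU\times\cV)\\ \gcd(u,v)=g}}\mathbf{1}\{\mu(u,v)=m\}\,e\Big(\frac{hN_1\bar v_1}{u_1}\Big).
\]

\textbf{Step 3.} We separate the variables in $\Sigma(Q,m)$. Fix $m$ and a box $Q=I\times J$ with corner $(U,V)$, and put $W_Q=(|\cU\cap I||\cV\cap J|)^{1/2}$. Since $\Phi_{uv}$ is nondecreasing,
\[
\mathbf{1}\{\mu(u,v)=m\}=\mathbf{1}\{\Phi_{uv}(m\theta)\le L(u,v)\}-\mathbf{1}\{\Phi_{uv}((m+1)\theta)\le L(u,v)\},
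\]
where the last term is omitted if $m=M$. For fixed $z$, both $\Phi_{uv}(z)$ and $L(u,v)$ are, on $Q$, sums of a function of $u$ and a function of $v$. So each indicator on the right has the form $\mathbf{1}\{p_u\le q_v\}$. By Lemma \ref{lem:sep} it is a linear combination of products of a unimodular function of $u$ and a unimodular function of $v$, with coefficients of total absolute value $O(\log K)$.

Split the range of $h$ into $O(\log K)$ dyadic intervals $[Z/2,Z)$ with $2\le Z\le2H$. Each resulting sum has the form in Lemma \ref{lem:BC}, with
\[
k=v_1,\quad l=u_1,\quad \vartheta=N_1,\quad X=2V/g,\quad Y=2U/g.
\]
Its coefficients satisfy $\|\alpha\|_2\|\beta\|_2\le W_Q$ and $\|\nu\|_2\le Z^{1/2}/H$. We have $\theta^3K\le X,Y\le2K/g$ and $Z\le M$, so $\vartheta Z/(XY)\le M^7/K\le1$. Lemma \ref{lem:BC} therefore gives
\begin{align*}
\Sigma(Q,m)&\ll K^\eps W_QH^{-1/2}\Big(H^{7/20}(K/g)^{19/20}+H^{1/2}(K/g)^{7/8}\Big)\\
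&\ll K^\eps W_Q\big(\theta^{3/20}K^{19/20}+K^{7/8}\big)\ \ll\ \theta^{3/20}K^{19/20+\eps}W_Q.
\end{align*}
Here we used \eqref{eq:H} and then $\theta\ge K^{-1/47}$.

By the Cauchy--Schwarz inequality $\sum_QW_Q\le RW\ll\theta^{-1/2}W\log K$, and $m$ takes $O(\theta^{-1})$ values. Substituting in \eqref{eq:Pg}, we obtain
\[
P_g\ll\big(\theta K+\theta^{-27/20}K^{19/20+\eps}\big)W.
\]
Since $\theta\asymp K^{-1/47}$, both terms in the bracket are $O(K^{46/47+\eps})$.
\end{proof}

\begin{remark}
Step 1 needs the two curvatures to add. For the representations of a difference $a-b$ one gets $\phi_u-\psi_v$ in place of $\phi_u+\psi_v$, and this need not be monotone. Our argument therefore concerns sums only.
\end{remark}

\subsection{Popular sums and progressions}

Summing Proposition \ref{prop} over $\ell$ and $N$ bounds the number of sums with many representations.

\begin{theorem}\label{thm:pop}
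Let $A$ and $B$ be convex sets with at most $n$ elements each. For every $r\ge1$,
\[
\#\{x\in\mathbb{R}:r_{A+B}(x)\ge r\}\ll\frac{n^{5-1/47+\eps}}{r^{6-1/47}}.
\]
\end{theorem}

The Szemer\'edi--Trotter bound for this quantity is $O(n^3/r^3)$. Theorem \ref{thm:pop} is stronger when $r>n^{2/3-1/420+\eps}$, and for $r\asymp n^{2/3}$ it gives the bound $O(n^{140/141+\eps})$ quoted in Section \ref{intro}. This is the range that governs equations in three variables.

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be convex sets with at most $n$ elements each. For every finite $S\subset\mathbb{R}$,
\[
\#\{(a,b)\in A\times B:a+b\in S\}\ll n^\eps(n|S|)^{234/281}.
\]
Consequently, if $A_1,A_2,A_3$ are convex sets with at most $n$ elements each and $c_0,\dots,c_3$ are real numbers with $c_1c_2c_3\ne0$, then the equation $c_1x_1+c_2x_2+c_3x_3=c_0$ has
\[
\ll n^{468/281+\eps}=n^{5/3-1/843+\eps}
\]
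solutions with $x_i\in A_i$. In particular \eqref{eq:main} holds.
\end{theorem}

A progression is determined by its first three terms and its length. Hence \eqref{eq:main} also bounds the number of $k$-term progressions in $A$ for each $k\ge3$.

\begin{remark}
By Example \ref{ex:two}, Theorem \ref{thm:main} fails if the gaps of $B$ are only assumed to be nondecreasing. Strictness enters through the fact that $\ell$ and $v$ determine the position of a step in $B$.
\end{remark}

\begin{remark}\label{rem:limit}
A saving $K^{-\eta}$, $0<\eta\le1$, in Proposition \ref{prop} gives the exponent $5/3-\eta/(18-3\eta)$ in Theorem \ref{thm:main} by the same proof. Sharper estimates for Kloosterman fractions have recently been announced by \cite{drz26} and \cite{pascadi26}. They should improve $\eta=1/47$, but we have not pursued this. Even $\eta=1$ would give only $8/5$, so the exponent $3/2$ needs a different argument.
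\end{remark}

\section{Application: Integer points near level curves}\label{appl}

Because Theorem \ref{thm:main} assumes no regularity, it can be applied after rounding. It therefore also counts approximate solutions.

\begin{theorem}\label{thm:near}
Let $\delta>0$ and let $F,G:\{1,\dots,n\}\to\mathbb{R}$ have all their second differences at least $\delta$. For every set $S$ of at most $n$ real numbers,
\[
\#\{(i,j):|F(i)+G(j)-s|\le\delta\text{ for some }s\in S\}\ll n^{5/3-1/843+\eps}.
\]
\end{theorem}

In particular, although a single level curve of $F(x)+G(y)$ can attain Jarn\'ik's bound, any $n$ of them fall short of it by a power of $n$ on average.

As an illustration take $F(x)=G(x)=n^2e^{x/n}$, $\delta=1$ and $S=\{2F(k):1\le k\le n\}$. Let $D$ be the number of integer points $(p,q)\in[-n/3,n/3]^2$ with
\[
|e^{p/n}+e^{q/n}-2|\le\frac1{3n^2}.
\]
These points lie within distance $O(1/n)$ of a convex arc of length about $n$. For each of them and each integer $k\in(n/3,2n/3]$, the pair $(k+p,k+q)$ is counted in Theorem \ref{thm:near}, with $s=2F(k)$. The pair determines $k$, because the elements of $S$ are more than $2$ apart. Hence $D\ll n^{2/3-1/843+\eps}$.

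For this smooth curve classical exponential sum methods do better (see \citealp{huxley96}). The point of the illustration is that any power saving in Theorem \ref{thm:main} contains a power saving over $n^{2/3}$ for integer points close to a curve. This helps to explain why exponential sums appear in a problem that is stated in terms of order alone.

\section{Conclusion}

Neither Jarn\'ik's theorem nor the Szemer\'edi--Trotter theorem gives the right exponent for three-term progressions in convex sets. The exponent now lies between $3/2$ and $468/281$. Whether it equals $3/2$, as \cite{bfr26} conjecture, remains open.

\newpage
\section*{Appendix}
\appendix
\section{Proofs}

Let $A=\{a_i\}$ and $B=\{b_j\}$ be convex sets with at most $n$ elements each, indexed in increasing order. For $x\in\mathbb{R}$ list the solutions of $a_i+b_j=x$ as $(i_t,j_t)$, $1\le t\le r_{A+B}(x)$, with $i_t$ increasing. Then $j_t$ is decreasing. Define
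\[
u_t=i_{t+1}-i_t,\qquad v_t=j_t-j_{t+1},\qquad \ell_t=a_{i_{t+1}}-a_{i_t}=b_{j_t}-b_{j_{t+1}}.
\]
A \emph{corner} of $x$ is a triple of consecutive solutions, numbered $t,t+1,t+2$. Its \emph{determinant} is $N_t=u_tv_{t+1}-u_{t+1}v_t$. The corner is \emph{$K$-small} if
\[
u_t,v_t,u_{t+1},v_{t+1}\le K\qquad\text{and}\qquad 1\le N_t\le K^3/n.
\]

\subsection{Useful lemmas}

The first lemma is the only deep result that we use. The other three are standard, and we prove them for completeness.

\begin{lemma}[{\citealp[Theorem 1]{bc18}}]\label{lem:BC}
Let $X,Y,Z\ge1$ and let $\vartheta$ be a nonzero integer. Let $\alpha_k,\beta_l,\nu_h$ be arbitrary complex numbers supported on the integers in $[X/2,X]$, $[Y/2,Y]$ and $[Z/2,Z]$, respectively. Write $\bar k$ for the inverse of $k$ modulo $l$. Then
\begin{align*}
\sum_h\sum_{\gcd(k,l)=1}&\alpha_k\beta_l\nu_h\,e\Big(\vartheta\frac{h\bar k}l\Big)\ll\|\alpha\|_2\|\beta\|_2\|\nu\|_2\Big(1+\frac{|\vartheta|Z}{XY}\Big)^{1/2}\\
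&\times\Big((XYZ)^{7/20+\eps}(X+Y)^{1/4}+(XYZ)^{3/8+\eps}(ZX+ZY)^{1/8}\Big).
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:fejer}
For every integer $H\ge1$ and every real $t$,
\[
\mathbf{1}\Big\{\|t\|\le\frac1{2H}\Big\}\le\frac{\pi^2}4\sum_{|h|<H}\frac1H\Big(1-\frac{|h|}H\Big)e(ht).
\]
\end{lemma}

\begin{proof}
The sum equals $(\sin(\pi Ht)/(H\sin\pi t))^2$, interpreted as $1$ at the integers. It is nonnegative and has period $1$. If $|t|\le1/(2H)$ then $|\sin\pi Ht|\ge2H|t|$ and $|\sin\pi t|\le\pi|t|$, so the sum is at least $4/\pi^2$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $K\ge2$, and let $(p_u)$ and $(q_v)$ be two families of at most $K$ real numbers each. There is a finite expansion
\[
\mathbf{1}\{p_u\le q_v\}=\sum_t\lambda_tf_t(u)f'_t(v)
\]
with $|f_t(u)|=|f'_t(v)|=1$ and $\sum_t|\lambda_t|\ll\log K$.
\end{lemma}

\begin{proof}
Replace each number by its rank among the $T\le2K$ distinct values that occur in the two families. This preserves all comparisons, and now $q_v-p_u$ is an integer in $(-T,T)$. So $p_u\le q_v$ if and only if $q_v-p_u$ is congruent modulo $2T$ to one of $0,\dots,T-1$. Fourier inversion on $\mathbb{Z}/2T\mathbb{Z}$ gives
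\[
\mathbf{1}\{p_u\le q_v\}=\sum_{-T<t\le T}\lambda_t\,e\Big(-\frac{tp_u}{2T}\Big)e\Big(\frac{tq_v}{2T}\Big),\qquad
\lambda_t=\frac1{2T}\sum_{d=0}^{T-1}e\Big(-\frac{td}{2T}\Big).
\]
Summing the geometric series shows that $|\lambda_t|\ll1/(1+|t|)$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $r\ge20$ and $K=20n/r$. If $r_{A+B}(x)\ge r$, then $x$ has at least $r/2$ corners that are $K$-small.
\end{lemma}

\begin{proof}
The number $\ell_t/u_t$ is the mean of a block of gaps of $A$. These blocks are disjoint and move to the right as $t$ grows, so $\ell_t/u_t$ is strictly increasing. The corresponding blocks of $B$ move to the left, so $\ell_t/v_t$ is strictly decreasing. Hence $v_t/u_t$ is strictly increasing. It follows that $N_t\ge1$, and that the angles $\omega_t$ between the vectors $(u_t,v_t)$ and $(u_{t+1},v_{t+1})$ add up to less than $\pi/2$.

Since $\sum u_t<n$ and $\sum v_t<n$, fewer than $2n/K=r/10$ indices $t$ have $\max(u_t,v_t)>K$. They affect fewer than $r/5$ corners. Fewer than $\pi r/20<r/6$ corners have $\omega_t>10/r$. This leaves at least $r-2-r/5-r/6\ge r/2$ corners, and for each of them
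\[
N_t\le2K^2\sin\omega_t\le20K^2/r=K^3/n.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:pop}}

The claim is trivial if $r>n$. It is also trivial if $r<20$, since $|A+B|\le n^2$. Assume that $20\le r\le n$ and that $A$ and $B$ have at least two elements each, and put $K=20n/r\in[20,n]$. By Lemma \ref{lem:corner} it suffices to show that the total number $C$ of $K$-small corners, over all $x$, satisfies
\begin{equation}\label{eq:C}
C\ll K^{5-1/47+\eps}.
\end{equation}
Indeed, the number of $x$ with $r_{A+B}(x)\ge r$ is at most $2C/r$.

\medskip
\textbf{Step 1.} We index the corners by their first step. Interchanging $A$ and $B$ reverses the order of the solutions and exchanges the roles of $u$ and $v$. It preserves the determinant of each corner and swaps its two distances. We may therefore count only the corners with $\ell_{t+1}\le\ell_t$.

For $\ell>0$ define
\begin{align*}
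\cU_\ell&=\{1\le u\le K:a_i-a_{i-u}=\ell\text{ for some }i\},\\
\cV_\ell&=\{1\le v\le K:b_{j+v}-b_j=\ell\text{ for some }j\}.
\end{align*}
For fixed $u$, the difference $a_i-a_{i-u}$ is strictly increasing in $i$. So for $u\in\cU_\ell$ the index $i$ is unique, and we put $a(\ell,u)=a_i$. In the same way we put $b(\ell,v)=b_j$ for $v\in\cV_\ell$. Counting the pairs $(i,u)$ and $(j,v)$ gives
\begin{equation}\label{eq:mass}
\sum_\ell|\cU_\ell|\le nK,\qquad\sum_\ell|\cV_\ell|\le nK.
\end{equation}

Consider a $K$-small corner with $(\ell_t,u_t,v_t)=(\ell,u,v)$. Then $(u,v)\in\cU_\ell\times\cV_\ell$, and the middle solution of the corner is $a(\ell,u)+b(\ell,v)=x$. Thus $(\ell,u,v)$ determines both $x$ and the corner. In particular $C\ll\sum_\ell|\cU_\ell||\cV_\ell|\le nK^2$, which proves \eqref{eq:C} when $n\le K^2$. From now on let $n>K^2$, so that every $K$-small corner has determinant at most $K$.

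\medskip
\textbf{Step 2.} We construct the functions in Assumption \ref{A1}. Let $I_A:\mathbb{R}\to\mathbb{R}$ be the piecewise linear interpolation of $I_A(a_i)=i$, with its first and last pieces extended linearly. The slopes are the reciprocals of the gaps, so $I_A$ is concave. Define $I_B$ in the same way.

Fix $\ell$. For $u\in\cU_\ell$, $v\in\cV_\ell$ and $0\le\sigma\le1$, write $a=a(\ell,u)$, $b=b(\ell,v)$ and put
\[
\phi_u(\sigma)=\sigma-\frac{I_A(a+\sigma\ell)-I_A(a)}u,\qquad
\psi_v(\sigma)=\frac{I_B(b)-I_B(b-\sigma\ell)}v-\sigma.
\]
The first function does not depend on $v$, and the second does not depend on $u$. Both are convex and vanish at $0$. The mean slope of $I_A$ on $[a-\ell,a]$ is $u/\ell$, so by concavity its slope to the right of $a$ is at most $u/\ell$. Hence $\phi_u\ge0$. The mean slope of $I_B$ on $[b,b+\ell]$ is $v/\ell$, so its slope to the left of $b$ is at least $v/\ell$. Hence $\psi_v\ge0$.

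\medskip
\textbf{Step 3.} We apply Proposition \ref{prop}. Take a $K$-small corner with first step $(\ell,u,v)$ and with $\sigma=\ell_{t+1}/\ell\in(0,1]$. Its third solution is $(a+\sigma\ell,b-\sigma\ell)$. Therefore
\begin{align*}
u_{t+1}&=I_A(a+\sigma\ell)-I_A(a)=u(\sigma-\phi_u(\sigma)),\\
v_{t+1}&=I_B(b)-I_B(b-\sigma\ell)=v(\sigma+\psi_v(\sigma)).
\end{align*}
This says that $(u,v)$ is $N_t$-extendable, where $1\le N_t\le K^3/n\le K$. Apply Proposition \ref{prop} for each $\ell$ and each $N\le K^3/n$. By the Cauchy--Schwarz inequality and \eqref{eq:mass},
\[
C\ll\frac{K^3}n\,K^{1-1/47+\eps}\sum_\ell(|\cU_\ell||\cV_\ell|)^{1/2}\le\frac{K^3}n\,K^{1-1/47+\eps}\,nK=K^{5-1/47+\eps}.
\]
This is \eqref{eq:C}.\qed

\section{Proof of Theorem \ref{thm:main}}

Let $r_1\ge r_2\ge\dots$ be the nonzero values of $r_{A+B}(s)$, $s\in S$, listed with multiplicity. Theorem \ref{thm:pop} with $r=r_k$ gives $k\ll n^{234/47+\eps}r_k^{-281/47}$, that is,
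\[
r_k\ll n^{234/281+\eps}k^{-47/281}.
\]
Summing over $k\le|S|$ proves the first claim.

For the second claim, note that two of $c_1,c_2,c_3$ have the same sign. After renumbering, and multiplying the equation by $-1$ if necessary, we may assume that $c_1,c_2>0$. A positive dilate of a convex set is convex. Apply the first claim to $A=\{c_1x:x\in A_1\}$, $B=\{c_2x:x\in A_2\}$ and $S=\{c_0-c_3x:x\in A_3\}$.\qed

\section{Proof of Theorem \ref{thm:near}}

Put $\tilde F=\lfloor3F/\delta\rfloor$ and $\tilde G=\lfloor3G/\delta\rfloor$. Rounding changes a second difference by less than $2$, so all second differences of $\tilde F$ and $\tilde G$ are positive.

Let $i_0$ be the first point at which $\tilde F$ attains its minimum. Then $\tilde F$ is strictly decreasing for $i\le i_0$ and strictly increasing for $i>i_0$. On each of these two ranges it is injective and its values form a convex set. Split the domain of $\tilde G$ in the same way.

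If $|F(i)+G(j)-s|\le\delta$, then $\tilde F(i)+\tilde G(j)$ is an integer within distance $5$ of $3s/\delta$. As $s$ ranges over $S$, these integers lie in a set of at most $11n$ elements. Theorem \ref{thm:main}, applied to this set and to each of the four pairs of convex sets, completes the proof.\qed

\small
\begin{thebibliography}{99}

\bibitem[Bettin and Chandee(2018)]{bc18}
Bettin, S. and Chandee, V. (2018), `Trilinear forms with Kloosterman fractions', \emph{Advances in Mathematics} \textbf{328}, 1234--1262.

\bibitem[Bloom(2025)]{bloom25}
Bloom, T. F. (2025), `Control and its applications in additive combinatorics', arXiv:2501.09470.

\bibitem[Bloom et~al.(2026)]{bfr26}
Bloom, T. F., F\"uhrer, J. and Roche-Newton, O. (2026), `Additive structure in convex sets', \emph{Combinatorica} \textbf{46}, article 7.

\bibitem[Bradshaw et~al.(2022)]{bhr22}
Bradshaw, P., Hanson, B. and Rudnev, M. (2022), `Higher convexity and iterated second moment estimates', \emph{Electronic Journal of Combinatorics} \textbf{29}(3), P3.6.

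\bibitem[Cushman et~al.(2026)]{cdw26}
Cushman, A., Demeter, C. and Wu, S. (2026), `Near optimal three-fold additive energy bound for points on convex curves', arXiv:2608.12316.

\bibitem[Dong et~al.(2026)]{drz26}
Dong, A., Robles, N. and Zeindler, D. (2026), `Bilinear forms with Kloosterman fractions and applications', arXiv:2601.00292.

\bibitem[Duke et~al.(1997a)]{dfi97a}
Duke, W., Friedlander, J. and Iwaniec, H. (1997a), `Bilinear forms with Kloosterman fractions', \emph{Inventiones Mathematicae} \textbf{128}, 23--43.

\bibitem[Duke et~al.(1997b)]{dfi97b}
Duke, W., Friedlander, J. and Iwaniec, H. (1997b), `Representations by the determinant and mean values of $L$-functions', in \emph{Sieve Methods, Exponential Sums, and their Applications in Number Theory}, Cambridge University Press, 109--115.

\bibitem[Elekes et~al.(2000)]{enr00}
Elekes, G., Nathanson, M. B. and Ruzsa, I. Z. (2000), `Convexity and sumsets', \emph{Journal of Number Theory} \textbf{83}, 194--201.

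\bibitem[Garaev(2000)]{garaev00}
Garaev, M. Z. (2000), `On lower bounds for the $L_1$-norm of exponential sums', \emph{Mathematical Notes} \textbf{68}, 713--720.

\bibitem[Huxley(1996)]{huxley96}
Huxley, M. N. (1996), \emph{Area, Lattice Points, and Exponential Sums}, Oxford University Press.

\bibitem[Iosevich et~al.(2006)]{ikrt06}
Iosevich, A., Konyagin, S., Rudnev, M. and Ten, V. (2006), `Combinatorial complexity of convex sequences', \emph{Discrete and Computational Geometry} \textbf{35}, 143--158.

\bibitem[Jarn\'ik(1926)]{jarnik26}
Jarn\'ik, V. (1926), `\"Uber die Gitterpunkte auf konvexen Kurven', \emph{Mathematische Zeitschrift} \textbf{24}, 500--518.

\bibitem[Pascadi(2026)]{pascadi26}
Pascadi, A. (2026), `Sums of Kloosterman fractions and applications', arXiv:2611.34917.

\bibitem[Schoen(2014)]{schoen14}
Schoen, T. (2014), `On convolutions of convex sets and related problems', \emph{Canadian Mathematical Bulletin} \textbf{57}, 877--883.

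\bibitem[Swinnerton-Dyer(1974)]{sd74}
Swinnerton-Dyer, H. P. F. (1974), `The number of lattice points on a convex curve', \emph{Journal of Number Theory} \textbf{6}, 128--135.

\end{thebibliography}

\end{document}
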